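\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\E{{\textnormal E}}
\newcommand\PP{{\textnormal P}}
\newcommand\eps{\varepsilon}
\newcommand\cE{{\mathcal E}}
\newcommand\cN{{\mathcal N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\card}{card}

\title{Asymptotic distribution of the Brownian cover time of compact manifolds in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be Brownian motion on a compact Riemannian manifold of dimension $d\geq3$, reflected at the boundary if there is one. Let $T_\eps$ be the time it needs to come within distance $\eps$ of every point. We prove that $T_\eps$ has Gumbel fluctuations as $\eps\to0$, with an explicit centring and with convergence of all moments. The centring contains a $\log\log(1/\eps)$ term that is absent on the discrete torus. A non-empty boundary is covered last and changes even the leading term. The constant term comes from the measure of the configurations of hyperplanes with non-empty intersection, following an approach of Pham to conjunctions of Gaussian fields. For stationary $W$ on a closed manifold, we also obtain Gumbel fluctuations for the cover time of every infinite compact subset.
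\end{abstract}

\section{Introduction}

Let $W$ be Brownian motion on a compact Riemannian manifold $M$ of dimension $d$. For $\eps>0$, the \emph{vacant set} at time $t$ is
$$V_\eps(t)=\{x\in M:\ \dist(x,W[0,t])>\eps\}.$$
We study the \emph{cover time} of a set $S\subset M$,
\begin{equation}
T_\eps(S)=\inf\{t\geq0:\ S\cap V_\eps(t)=\emptyset\},
\end{equation}
as $\eps\to0$. The main case is $S=M$. The event $\{T_\eps(S)>t\}$ says that the random field $x\mapsto\dist(x,W[0,t])$ exceeds the level $\eps$ somewhere on $S$. So the problem is to find the probability that an excursion set is non-empty. Three lines of earlier work bear on it.

The first gives the leading order. Let $d\geq3$, and let $\kappa=d(d-2)\omega_d/2$ be the Newtonian capacity of the unit ball, where $\omega_d$ is its volume. After the work of Matthews \cite{Ma} on spheres, Dembo, Peres and Rosen \cite{DPR} proved that, on a manifold without boundary,
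\begin{equation}\label{first}
T_\eps(M)\sim\frac{d\,\mathrm{vol}(M)}{\kappa}\,\eps^{2-d}\log\frac1\eps\qquad\text{almost surely}.
\end{equation}
Goodman and den Hollander \cite{GH} obtained the large deviations on the torus. The Poisson clumping heuristic \cite{Al} suggests a Gumbel limit. To our knowledge, however, neither the limit law nor the second term in (\ref{first}) has been established, even on the torus. Dimension two behaves differently \cite{DPRZ,BRZ} and is not considered here.

The second concerns graphs. Belius \cite{Be} proved the Gumbel law for random walk on the discrete torus of dimension $d\geq3$. Prata \cite{Pr} and Berestycki, Hermon and Teyssier \cite{BHT} treated wider classes of graphs, using factorial moments and exponential approximations of hitting times. There the last holes are single vertices. In the continuum they have a random size and shape, and both enter the answer.

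The third concerns independently placed balls. Janson \cite{Ja} found the Gumbel law for the number of balls needed, and Hall \cite{Ha} showed that the last holes resemble the cells of a Poisson hyperplane mosaic. Penrose \cite{Pe} determined the effect of a boundary, and Penrose and Yang \cite{PY} studied the rate of convergence. These works rely on the independence of the balls.

We obtain the limit law for Brownian motion by adapting the plan that Pham \cite{Ph} used for the conjunction probability of smooth Gaussian fields. That plan has two parts. First, the excursion sets are trapped between balls of two nearly equal radii, by a result of Aza\"\i s and Wschebor \cite{AW}. The probability then reduces to the measure of the configurations of balls with non-empty intersection. Second, this measure is computed by repeated use of Crofton's formula. Here two nearly equal radii reduce the problem to finite sets, and spectral estimates take the place of the Rice formula. The holes are much smaller than $\eps$, so the balls around them look like half-spaces, and the configurations to be measured consist of hyperplanes.

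\medskip
\textbf{Assumption $A$.}
\begin{itemize}
\item[i.] $M$ is a compact connected smooth Riemannian manifold of dimension $d\geq3$. Its boundary is empty or smooth.
\item[ii.] $W$ has generator $\frac12\Delta$, is normally reflected on $\partial M$, and starts at an arbitrary point $x_0\in M$.
\end{itemize}
Put
$$(\Sigma,v)=\begin{cases}(M,\ \mathrm{vol}(M))&\text{if }\partial M=\emptyset,\\ (\partial M,\ 2\,\mathrm{vol}(M))&\text{otherwise},\end{cases}\qquad
a=\frac{(d-2)\,\omega_{d-1}}{d\,\omega_d},\qquad U_\eps(S)=\frac{\kappa\,\eps^{d-2}}{v}\,T_\eps(S).$$
A compact set $S$ is \emph{admissible of dimension} $m\geq1$ if it lies in an $m$-dimensional smooth submanifold of $\Sigma$, has positive $m$-dimensional volume $\lambda_m(S)$, and has relative boundary of volume zero. The set $\Sigma$ itself is admissible, of dimension $d$ or $d-1$.

\begin{theorem}\label{main}
Suppose that Assumption $A$ holds. For an admissible set $S$ of dimension $m$, let
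\begin{equation}\label{centre}
b_\eps(S)=m\log\frac1\eps+m\log\log\frac1\eps+\log\big(m^m\rho_m\lambda_m(S)\big),\qquad \rho_m=\omega_m\Big(\frac a2\Big)^m.
\end{equation}
Then, for every $z\in\R$,
\begin{equation}\label{gumbel}
\lim_{\eps\to0}\PP\big(U_\eps(M)-b_\eps(\Sigma)\leq z\big)=\lim_{\eps\to0}\PP\big(U_\eps(S)-b_\eps(S)\leq z\big)=\exp(-e^{-z}),
\end{equation}
and in both cases all moments converge. In particular, with $\gamma$ the Euler constant,
$$\E\,T_\eps(M)=\frac{v}{\kappa\,\eps^{d-2}}\big(b_\eps(\Sigma)+\gamma+o(1)\big).$$
\end{theorem}

Section 2 reduces the theorem to a probabilistic proposition and a geometric one, which are proved in Sections 3 and 4. Section 4 also contains examples, among them the Gumbel law for arbitrary infinite compact subsets of $\Sigma$. Section 5 compares (\ref{centre}) with the formulas of Janson and Belius.

We use the following notation.
\begin{itemize}
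\item[-] $B(x,r)$ is a closed ball, and $S^{+r}$ is the set of points within distance $r$ of $S$.
\item[-] $\omega_j$ is the volume of the unit ball of $\R^j$, and $\sigma$ is the uniform probability on the unit sphere of $\R^d$.
\item[-] $\mu_j(K)$ is the $j$th intrinsic volume of a compact convex set $K$. For a finite set $Y$, $\mu_1(Y)$ refers to its convex hull.
\item[-] A set is $r$-separated if its points are at mutual distances at least $r$. An $r$-\emph{net} of $S$ is an $r$-separated subset of the largest possible cardinality $N(S,r)$. Its $r$-neighbourhood contains $S$.
\item[-] $C$ and $c$ are positive constants independent of $\eps$. We often use that an $r$-separated subset of a ball of radius $qr$, $q\geq1$, has at most $Cq^d$ points.
\item[-] $\PP_*$ is the law of $W$ started from the normalized volume.
\end{itemize}

\section{Proof of the main theorem}

Let $\Theta$ be the motion-invariant measure on the hyperplanes of $\R^d$, normalized so that the hyperplanes meeting a compact convex set $K$ have measure $\mu_1(K)$. Take a Poisson process of hyperplanes with intensity $a\Theta$. Its \emph{cells} are the components of the complement of their union. For compact $K\subset\R^d$, let
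$$H(K)=\E\,\card\{\text{cells meeting }K\}.$$

\begin{proposition}\label{prob}
Let Assumption $A$ hold. Suppose that there are positive constants $\rho_0,\ldots,\rho_d$ such that
\begin{equation}\label{poly}
H(K)=\sum_{j=0}^d\rho_j\,\mu_j(K)\qquad\text{for every compact convex }K\subset\R^d,
\end{equation}
and define $b_\eps$ by the first formula in (\ref{centre}) with these constants. Then (\ref{gumbel}) holds, with convergence of all moments.
\end{proposition}

\begin{proposition}\label{geom}
For a non-empty compact convex set $K\subset\R^d$, let
$$I_j(K)=\Theta^{\otimes j}\big\{(\Pi_1,\ldots,\Pi_j):\ K\cap\Pi_1\cap\dots\cap\Pi_j\neq\emptyset\big\},\qquad I_0(K)=1.$$
Then
$$H(K)=\sum_{j=0}^d\frac{a^j}{j!}\,I_j(K)\qquad\text{and}\qquad I_j(K)=\frac{j!\,\omega_j}{2^j}\,\mu_j(K).$$
\end{proposition}

By Proposition \ref{geom}, (\ref{poly}) holds with $\rho_j=\omega_j(a/2)^j$. Proposition \ref{prob} then gives Theorem \ref{main}. The formulas of Proposition \ref{geom} belong to the classical theory of hyperplane mosaics (see \cite{SW}), and we include their short proof. The new statement is Proposition \ref{prob}.

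\section{Proof of Proposition \ref{prob}}

If $\partial M=\emptyset$, put $\widetilde M=M$ and $\bar x=x$. Otherwise let $\widetilde M$ be the double of $M$, with the smooth structure given by normal collar coordinates, and let $\bar x$ be the mirror image of $x$. In both cases $\widetilde M$ is a closed connected manifold of volume $v$ with a Lipschitz metric. For $F\subset M$ write $\widetilde F=F\cup\bar F$. Thus $\widetilde F=F$ when $F\subset\Sigma$.

Composing the charts of a finite atlas with affine maps gives, for each $x\in\widetilde M$, a chart $\Phi_x$ with $\Phi_x(0)=x$ in which the metric tensor is $I+O(|y|)$. Hence, uniformly in $x$ and for small $R$,
\begin{equation}\label{chart}
\dist(\Phi_x(y),\Phi_x(y'))=(1+O(R))\,|y-y'|,\qquad |y|,|y'|\leq R.
\end{equation}

We recall some potential theory \cite{PS}. Let $K\subset\R^d$ be a finite union of closed balls. Its equilibrium measure $\nu_K$ is carried by $\partial K$ and has mass $\capa(K)$. The potential
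$$e_K(y)=\frac1\kappa\int|x-y|^{2-d}\,\nu_K(dx)$$
is the probability that Brownian motion started at $y$ hits $K$. It is continuous, equals $1$ on $K$, and satisfies $-\frac12\Delta e_K=\nu_K$. It minimizes $\frac12\int|\nabla f|^2$ among functions that are at least $1$ on $K$ and vanish at infinity, and the minimum is $\capa(K)$. Every probability measure on $K$ has energy at least $1/\capa(K)$ for the kernel $\kappa^{-1}|x-y|^{2-d}$. Capacity is monotone, subadditive and homogeneous of degree $d-2$.

We need four lemmas. The first shows where the constant $a$ comes from.

\begin{lemma}\label{lcap}
\begin{itemize}
\item[(i)] Fix $L$. As $\eta\to0$, uniformly over non-empty finite sets $Y\subset B(0,L)$,
$$\capa\big((\eta Y)^{+1}\big)=\kappa\big(1+a\eta\,\mu_1(Y)+o(\eta)\big).$$
\item[(ii)] For all $y\in\R^d$, $\ \capa(\{0,y\}^{+1})\geq\kappa\,(1+c\min(1,|y|))$.
\end{itemize}
\end{lemma}

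\begin{proof}
(i) Let $K=(\eta Y)^{+1}$ and $h_Y(\theta)=\max_{y\in Y}\langle y,\theta\rangle$. A point $x\in\partial K$ satisfies $\min_{y\in Y}|x-\eta y|=1$, so $|x|=1+\eta h_Y(x/|x|)+O(\eta^2)$. The identity $e_K(0)=1$ therefore gives
$$\capa(K)=\kappa+(d-2)\,\eta\int h_Y(x/|x|)\,\nu_K(dx)+O(\eta^2).$$
Take any sequence $\eta\to0$, with $Y$ allowed to vary. Every weak limit of $\nu_K$ is a measure on the unit sphere whose potential equals $1$ in the open unit ball. Expanding the kernel in spherical harmonics shows that this measure is $\kappa\sigma$. The functions $h_Y$ are uniformly bounded and uniformly Lipschitz, so the integral above equals $\kappa\int h_Y\,d\sigma+o(1)$. Finally, the mean width formula gives $\int h_Y\,d\sigma=\frac{\omega_{d-1}}{d\omega_d}\mu_1(Y)$.

(ii) The average of the uniform probabilities on the two spheres has energy $(1+q)/(2\kappa)$, where
$$q=\int\min(1,|y+\theta|^{2-d})\,\sigma(d\theta).$$
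So the capacity is at least $2\kappa/(1+q)\geq\kappa(1+(1-q)/2)$. If $\langle\theta,y\rangle\geq|y|/2$, then $|y+\theta|^2\geq1+|y|$. Hence $1-q\geq c\min(1,|y|)$.
\end{proof}

The second lemma combines an inequality of Aldous and Brown \cite{AB} with the relation between capacity and the first eigenvalue of a manifold with small holes (see \cite{CF}). We need an error term that is uniform in the positions of the holes, so we give the proof.

\begin{lemma}\label{leig}
Fix $k$. Let $0<10r\leq R$, with $R$ small enough, and let $F\subset M$ be non-empty with $\card\widetilde F\leq k$. Suppose that $\widetilde F=\bigcup_j\Phi_{x_j}(Y_j)$, where the $Y_j\subset B(0,R/10)$ are non-empty and the $x_j$ are at mutual distances at least $3R$. There is a number $\Lambda=\Lambda(F,r)$ such that
\begin{equation}\label{expo}
(1-Cr^{d-2})\,e^{-\Lambda t}\leq\PP_*\big(F\subset V_r(t)\big)\leq e^{-\Lambda t}\qquad\text{for all }t\geq0,
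\end{equation}
and
\begin{equation}\label{eig}
v\Lambda=\Big(1+O\big(R+\sqrt{r/R}\big)\Big)\sum_j\capa(Y_j^{+r}).
\end{equation}
The constants depend only on $M$ and $k$.
\end{lemma}

\begin{proof}
Let $K=\widetilde F^{+r}$ and $\cE(f,g)=\frac12\int_{\widetilde M}\langle\nabla f,\nabla g\rangle$. Define $\Lambda$ as the minimum of $\cE(f,f)/\int f^2$ over $H_0^1(\widetilde M\setminus K)$. When $\partial M\neq\emptyset$, the quotient of $f$ is at least the smaller of its quotients on the two halves, so the minimum is attained by an even function. In both cases, then, $\Lambda$ is the lowest eigenvalue for $W$ killed on $F^{+r}$.

Let $\phi\geq0$ be such a minimizer with $\int\phi^2=v$, and let $\phi_0$ be its mean value. By the spectral theorem, the probability in (\ref{expo}) lies between $\phi_0^2e^{-\Lambda t}$ and $e^{-\Lambda t}$. The Poincar\'e inequality gives $1-\phi_0^2\leq C\Lambda$. Since $\capa(Y_j^{+r})$ is of order $r^{d-2}$, (\ref{expo}) follows from (\ref{eig}).

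By (\ref{chart}), $K$ lies between the two sets $\bigcup_j\Phi_{x_j}(Y_j^{+r_\pm})$, where $r_\pm=r(1\pm CR)$. The equilibrium potential of $Y_j^{+r_-}$ is at least $(r_-/r_+)^{d-2}$ on $Y_j^{+r_+}$, so the capacities of these two sets differ by a factor $1+O(R)$. As $\Lambda$ is monotone in $K$, it suffices to prove (\ref{eig}) for $K=\bigcup_j\Phi_{x_j}(K_j)$ with $K_j=Y_j^{+r_\pm}\subset B(0,R/4)$. We keep the notation $\Lambda,\phi,\phi_0$ for this set.

Let $\chi$ be a fixed smooth cutoff, rescaled to equal $1$ on $B(0,R/2)$ and $0$ outside $B(0,R)$. Put $\psi_j=\chi e_{K_j}$. On the annulus between these two balls, $e_{K_j}+R|\nabla e_{K_j}|\leq C(r/R)^{d-2}$. Hence, for the Euclidean Laplacian,
\begin{equation}\label{lap}
-\tfrac12\Delta\psi_j=\nu_{K_j}+q_j,\qquad |q_j|\leq Cr^{d-2}R^{-d}\,\mathbb I_{B(0,R)}.
\end{equation}
Let $\psi=\sum_j\psi_j\circ\Phi_{x_j}^{-1}$, a sum of functions with disjoint supports. Then $1-\psi\in H^1_0(\widetilde M\setminus K)$ and $\cE(\psi,\psi)\leq Cr^{d-2}$, so $\Lambda\leq Cr^{d-2}$. The function $w=\phi_0-\phi$ has mean zero, and the Sobolev--Poincar\'e inequality gives
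\begin{equation}\label{sob}
\|w\|_{2d/(d-2)}^2\leq C\cE(w,w)\leq Cr^{d-2},\qquad \phi_0=1+O(r^{d-2}).
\end{equation}
Testing the eigenvalue equation against $1-\psi$, we get
$$\Lambda\int\phi\,(1-\psi)=\cE(w,\psi).$$
The left side is $v\Lambda(1+O(R))$, because $\int\phi\psi\leq CR^{d/2}$. On the right side, replacing the metric by the Euclidean one in each chart costs at most $CR\,\cE(w,w)^{1/2}\cE(\psi,\psi)^{1/2}\leq CRr^{d-2}$. In the $j$th chart, (\ref{lap}) gives
$$\tfrac12\int\nabla w\cdot\nabla\psi_j=\phi_0\capa(K_j)+\int wq_j.$$
Indeed, this identity holds when $\phi$ is replaced by a Lipschitz function vanishing near $K$, and it extends by density. By H\"older's inequality and (\ref{sob}), the last integral is $O(r^{d-2}(r/R)^{(d-2)/2})$. This proves (\ref{eig}).
\end{proof}

From now on, $b=b(\eps)$ tends to infinity and $b=O(\log(1/\eps))$. For $z\in\R$ and $\delta\geq0$, put
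$$s=\frac\eps b,\qquad t_z=\frac{v\,(b+z)}{\kappa\,\eps^{d-2}},\qquad V^\delta=V_{\eps-\delta s}(t_z),\qquad V=V^0.$$
The length $s$ will be the size of a hole. We have $U_\eps(S)\leq b+z$ if and only if $S\cap V=\emptyset$. If $F$ is a $\delta s$-net of a set $D$, the two radii $\eps$ and $\eps-\delta s$ give
\begin{equation}\label{sand}
\{F\cap V\neq\emptyset\}\subset\{D\cap V\neq\emptyset\}\subset\{F\cap V^\delta\neq\emptyset\}.
\end{equation}

\begin{lemma}\label{lvac}
Fix $k$, $z$ and $\delta$. The following hold as $\eps\to0$, uniformly over $F\subset M$ with $\card\widetilde F\leq k$.
\begin{itemize}
\item[(i)] Fix $L$. If $\widetilde F=\bigcup_j\Phi_{x_j}(sY_j)$, where the $Y_j\subset B(0,L)$ are non-empty and the $x_j$ are at mutual distances at least $3\eps b^3$, then
$$\PP_*(F\subset V^\delta)=(1+o(1))\prod_j\exp\big(-b-z+(d-2)\delta-a\mu_1(Y_j)\big).$$
\item[(ii)] In general, $\widetilde F$ has a partition into classes $F_j$ of diameter at most $C\eps b^3$, such that points within distance $5\eps b^3$ of each other belong to the same class, and
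$$\PP_*(F\subset V^\delta)\leq C\prod_j\exp\big(-b-c\min(b,\,s^{-1}\diam F_j)\big).$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $r=\eps-\delta s$. Then $s/r\sim1/b$ and
\begin{equation}\label{shift}
\kappa r^{d-2}t_z/v=b+z-(d-2)\delta+o(1).
\end{equation}
If $R$ is of order $\eps b^3$, the error in (\ref{eig}) changes $\Lambda t_z$ by $O(\eps b^4+b^{-1/2})=o(1)$. So (i) follows from Lemma \ref{leig} with $R=\eps b^3$ and Lemma \ref{lcap}(i) with $\eta=s/r$.

For (ii), consider $R=100^i\eps b^3$ for $1\leq i\leq k^2$. The intervals $(R/20,4R]$ are disjoint, so one of them contains no distance between two points of $\widetilde F$. For that $R$, being within distance $R/20$ is an equivalence relation on $\widetilde F$, and distinct classes are more than $4R$ apart. Choose $x_j$ in each class and apply Lemma \ref{leig}. Then bound the capacity of each class from below by Lemma \ref{lcap}(ii), applied to two points realizing its diameter.
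\end{proof}

We record three consequences. First, (\ref{sand}) with $\delta=1$ gives
\begin{equation}\label{union}
\PP_*(\Gamma\cap V\neq\emptyset)\leq C\,N(\Gamma,s)\,e^{-b}\qquad\text{for all }\Gamma\subset\Sigma.
\end{equation}

Second, a finite set $J\subset\R^d$ lies in a single cell with probability $e^{-a\mu_1(J)}$. Inclusion--exclusion within each cell therefore gives, for finite $Y$,
$$H(Y)=\sum_{\emptyset\neq J\subset Y}(-1)^{\card J+1}e^{-a\mu_1(J)}.$$
Let $F_j=\Phi_{x_j}(sY_j)\subset\Sigma$ be as in Lemma \ref{lvac}(i), and expand each indicator $\mathbb I_{\{F_j\cap V^\delta\neq\emptyset\}}$ in the same way. The number of terms is bounded and $H(Y_j)\geq1$, so
\begin{equation}\label{hit}
\PP_*(F_j\cap V^\delta\neq\emptyset\ \text{ for all }j)=(1+o(1))\prod_je^{-b-z+(d-2)\delta}H(Y_j).
\end{equation}

Third, for compact sets $K,K'\subset\R^d$,
\begin{equation}\label{cont}
K'\subset K^{+\delta}\quad\Longrightarrow\quad H(K')\leq e^{(d-2)\delta}H(K).
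\end{equation}
For finite sets, apply (\ref{hit}) on a flat torus with isometric charts: if $sK'$ meets $V$, then $sK$ meets $V^\delta$. The general case follows because cells are open, so that $H(K')$ is the supremum of $H$ over the finite subsets of $K'$.

The last lemma is a Poisson approximation. As in the double-sum method \cite{Pi}, it uses blocks separated by gaps.

\begin{lemma}\label{lpois}
Fix $z$, $A$, $L$ and an integer $\ell\geq2$. For each $\eps$, let $(D_i)$ be non-empty compact subsets of $\Sigma$ of diameter at most $Ls$, at mutual distances at least $\ell s$, with $N(\bigcup_iD_i,s)\leq Ae^b$. Choose $x_i\in D_i$ and put
$$D_i^*=s^{-1}\Phi_{x_i}^{-1}(D_i),\qquad h=e^{-b}\sum_iH(D_i^*).$$
Then $h\leq e^{2(d-2)}A$ for small $\eps$, and
$$\limsup_{\eps\to0}\Big|\PP_*\Big(V\cap\bigcup_iD_i=\emptyset\Big)-\exp(-he^{-z})\Big|\leq\zeta(\ell),$$
where the function $\zeta$ depends only on $M$, $z$ and $A$, and $\zeta(\ell)\to0$ as $\ell\to\infty$.
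\end{lemma}

\begin{proof}
Let $F_i=\Phi_{x_i}(sY_i)$ be a $\delta s$-net of $D_i$. Its cardinality is bounded in terms of $L$ and $\delta$. By (\ref{chart}) and (\ref{cont}),
\begin{equation}\label{netH}
H(Y_i)\leq H(D_i^*)\leq e^{2(d-2)\delta}H(Y_i).
\end{equation}
Taking $\delta=1$ and using $H(Y_i)\leq\card Y_i$ gives the bound on $h$.

Let $X$ be the number of blocks that meet $V$. Its $k$th factorial moment $\E_*(X)_k$ is the sum, over $k$-tuples of distinct blocks, of the probability that all of them meet $V$. Call a tuple \emph{crowded} if two of its points $x_i$ are closer than $3\eps b^3=3b^4s$.

$\bullet$ For a tuple that is not crowded, combine (\ref{sand}), (\ref{hit}) and (\ref{netH}), and let $\delta\to0$ after $\eps\to0$. The probability is then uniformly $(1+o(1))\prod e^{-b-z}H(D_i^*)$. There are $O(e^{(k-1)b}b^{4d})$ crowded tuples, and the corresponding products are $O(e^{-kb})$. So the tuples that are not crowded contribute $(he^{-z})^k+o(1)$.

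$\bullet$ For crowded tuples, let $\cN$ be the union of $s$-nets of the blocks. It is $s$-separated and has at most $Ae^b$ points. By (\ref{sand}), their contribution is at most the sum of $\PP_*(F\subset V^1)$ over the $k$-tuples $F$ of distinct points of $\cN$ that contain a pair at a distance between $\ell s$ and $5\eps b^3$.

Apply Lemma \ref{lvac}(ii), and sum separately over each partition of $\{1,\ldots,k\}$. A class with diameter in $[ps,(p+1)s)$ can be chosen in at most $CAe^b(p+1)^{dk}$ ways. Each class thus contributes a factor at most
$$C\sum_{0\leq p\leq Cb^4}(p+1)^{dk}e^{-c\min(b,p)}\leq C.$$
For the class containing the pair, the sum starts at $p=\ell$, and it is at most $Ce^{-c\ell/2}+o(1)$.

We have shown that
$$\limsup_{\eps\to0}\big|\E_*(X)_k-(he^{-z})^k\big|\leq C_ke^{-c_k\ell},$$
with constants independent of $L$ and $\ell$. By the Bonferroni inequalities, for every $n$,
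$$\Big|\PP_*(X=0)-\sum_{k<n}\frac{(-1)^k}{k!}\E_*(X)_k\Big|\leq\frac{\E_*(X)_n}{n!}.$$
We may therefore take
$$\zeta(\ell)=\inf_n\Big(\frac{2\,(e^{2(d-2)-z}A)^n}{n!}+\sum_{k\leq n}C_ke^{-c_k\ell}\Big).\qedhere$$
\end{proof}

We now prove the proposition in four steps. We take $b=b_\eps(S)$ for an admissible target $S$, and $b=b_\eps(\Sigma)$ for the target $M$.

\medskip
$\bullet$ \emph{Step 1: admissible sets, under $\PP_*$.} Let $S$ be admissible of dimension $m$. By the choice of $b$,
\begin{equation}\label{norm}
\rho_m\lambda_m(S)\,s^{-m}e^{-b}\to1.
\end{equation}
In particular $N(S,s)\leq Ae^b$ for some $A$.

Fix $\ell$. By Vitali's covering theorem, all of $S$ except a volume at most $1/\ell$ is covered by finitely many disjoint sets $\Psi(Q)$ in its relative interior. Here $Q\subset\R^m$ is a closed cube, and $\Psi$ is a smooth embedding of a neighbourhood of $Q$ with
$$|y-y'|\leq\dist(\Psi(y),\Psi(y'))\leq2|y-y'|.$$
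Fill each $Q$ with a grid of cubes of side $\ell^2s$, separated by gaps of width $\ell s$. Let the $D_i$ be their images. For small $\eps$ they satisfy the hypotheses of Lemma \ref{lpois}, and $\sum_i\lambda_m(D_i)=\lambda_m(S)+O(1/\ell)+o(1)$.

Linearize $\Phi_{x_i}^{-1}\circ\Psi$. Uniformly in $i$, the set $D_i^*$ is then within Hausdorff distance $o(1)$ of an $m$-dimensional parallelepiped $K_i$ with
$$\mu_m(K_i)=(1+o(1))\,s^{-m}\lambda_m(D_i)\geq c\,\ell^{2m},\qquad \mu_j(K_i)\leq C\ell^{2j}\quad(j<m).$$
By (\ref{poly}) and (\ref{cont}),
$$H(D_i^*)=\rho_ms^{-m}\lambda_m(D_i)\big(1+O(\ell^{-2})+o(1)\big).$$
With (\ref{norm}), this gives $h=1+O(1/\ell)+o(1)$.

Let $\Gamma=S\setminus\bigcup_iD_i$. Its $s$-neighbourhood in the submanifold has volume $O(1/\ell)+o(1)$, so $N(\Gamma,s)\leq(C/\ell+o(1))e^b$. By (\ref{union}), $\Gamma$ meets $V$ with probability at most $C/\ell+o(1)$. Applying Lemma \ref{lpois} and letting $\ell\to\infty$, we obtain
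$$\PP_*(U_\eps(S)\leq b+z)\to\exp(-e^{-z}).$$
This includes the target $M$ when $\partial M=\emptyset$.

\medskip
$\bullet$ \emph{Step 2: the boundary is covered last.} Let $\partial M\neq\emptyset$, so that $e^b$ is of order $s^{1-d}$. Fix $\delta\in(0,1]$ and a $\delta s$-net $\cN$ of $M$. For $x\in\cN$ put $\xi(x)=\dist(x,\partial M)/s$. Then $\dist(x,\bar x)=2s\xi(x)$. The set $\{x,\bar x\}$ forms either two classes or one in Lemma \ref{lvac}(ii), so
$$\PP_*(x\in V^\delta)\leq Ce^{-2b}+Ce^{-b-c\min(b,\xi(x))}\,\mathbb I_{\{\xi(x)\leq Cb^4\}}.$$
The net has at most $C_\delta s^{-d}$ points, and $s^{-d}e^{-2b}=O(s^{d-2})\to0$. For $p\leq Cb^4$, at most $C_\delta e^b$ of its points satisfy $p\leq\xi(x)<p+1$. Hence, for every $L\geq0$,
\begin{equation}\label{deep}
\sum_{x\in\cN,\ \xi(x)\geq L}\PP_*(x\in V^\delta)\leq C_\delta e^{-cL}+o(1).
\end{equation}

Suppose now that $\xi(x)<L$, and let $x'$ be the nearest point of $\partial M$. The points $x,x',\bar x$ are equally spaced on a coordinate line of the collar. In the chart $\Phi_{x'}$, rescaled by $s$, they become $y$, $0$ and $-y+o(1)$. Adding the middle point changes $\mu_1$ by $o(1)$. So Lemma \ref{lvac}(i) gives, uniformly,
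$$\PP_*(x\in V^\delta,\ x'\notin V^\delta)=\PP_*(x\in V^\delta)-\PP_*(\{x,x'\}\subset V^\delta)=o(e^{-b}).$$
There are $O(e^b)$ such points $x$. Using (\ref{sand}) and (\ref{deep}), and letting $L\to\infty$ after $\eps\to0$, we find
$$\PP_*(V\cap\partial M\neq\emptyset)\leq\PP_*(V\neq\emptyset)\leq\PP_*(V^\delta\cap\partial M\neq\emptyset)+o(1).$$
The left side tends to $1-\exp(-e^{-z})$ by Step 1. For the right side, apply Step 1 with the radius $r=\eps-\delta s$. By (\ref{shift}) and $b_r(\Sigma)=b+o(1)$, its limit is $1-\exp(-e^{-z+(d-2)\delta})$. Letting $\delta\to0$ proves (\ref{gumbel}) for $M$ under $\PP_*$.

\medskip
$\bullet$ \emph{Step 3: tail bounds.} Let $S$ be admissible or equal to $M$. Put $S_0=S$ in the first case and $S_0=\Sigma$ in the second.

Let $\cN$ be an $s$-net of $S$ and $\Lambda_x=\Lambda(\{x\},\eps-s)$. By (\ref{eig}), with $R$ chosen as in Lemma \ref{lvac}(ii), we have $v\Lambda_x\geq\kappa\eps^{d-2}/2$ for small $\eps$. Therefore, for all $z\geq0$,
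\begin{equation}\label{upper}
\PP_*(U_\eps(S)>b+z)\leq\sum_{x\in\cN}e^{-\Lambda_xt_z}\leq e^{-z/2}\sum_{x\in\cN}e^{-\Lambda_xt_0}\leq Ce^{-z/2}.
\end{equation}
The last sum is bounded by (\ref{expo}) and Lemma \ref{lvac}. When $S=M$ has a boundary, we also use (\ref{deep}) with $L=0$.

Let $S'\subset S_0$ be admissible, of the same dimension as $S_0$, and fix $p\geq1$. We claim that
\begin{equation}\label{lower}
\PP_*(U_\eps(S')\leq b-z)\leq C(e^{-z}+b^{-p})\qquad\text{for all }z\geq0.
\end{equation}
By monotonicity we may assume $z\leq b/2$. Let $X$ be the number of points of an $s$-net of $S'$ that lie in $V_\eps(t_{-z})$. Apply Lemma \ref{leig} with $r=\eps$ and $R=\eps b^{2p+2}$. One point is vacant with probability $e^{z-b}(1+O(b^{-p}))$, so $\E_*X\geq ce^z$. Two points at distance at least $3R$ are vacant with probability $e^{2(z-b)}(1+O(b^{-p}))$.

For two closer points $x,x'$, use Lemma \ref{leig} with $100R$ in place of $R$, together with Lemma \ref{lcap}(ii). They are both vacant with probability at most
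$$Ce^{z-b}\exp\big(-c\min(b,\dist(x,x')/s)\big).$$
The sum of this bound over such $x'$ is at most $Ce^{z-b}$. Thus $\mathrm{Var}_*X\leq Cb^{-p}(\E_*X)^2+C\,\E_*X$, and Chebyshev's inequality gives (\ref{lower}).

\medskip
$\bullet$ \emph{Step 4: the starting point and the moments.} For $\tau>0$, let $U^\tau_\eps$ be defined as $U_\eps$, but from the path $(W_{\tau+t})_{t\geq0}$. Then
\begin{equation}\label{later}
U_\eps(S)\leq U_\eps^\tau(S)+\kappa\eps^{d-2}\tau/v.
\end{equation}
Under $\PP_*$ the two sides, centred by $b$, have the same limit law. Since they are ordered, their difference tends to zero in probability. The difference also tends to zero under any absolutely continuous initial law. As $\tau\to\infty$, the law of $W_\tau$ converges in total variation to the normalized volume. Hence (\ref{gumbel}) holds for every absolutely continuous initial law.

Now start $W$ at $x_0$. We use two standard consequences of the Gaussian upper bound for the heat kernel, with Neumann conditions if $\partial M\neq\emptyset$ (see \cite{St}). For $0<\tau\leq1$, the density of $W_\tau$ is at most $C\tau^{-d/2}$. For fixed $r>0$, the path leaves $B(x_0,r)$ before time $\tau$ with probability at most $Ce^{-c/\tau}$.

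Let $S_r=\{x\in S_0:\dist(x,x_0)\geq2r\}$. This set is admissible for all small $r$ outside a countable set. The difference $b_\eps(S_r)-b$ does not depend on $\eps$ and tends to zero with $r$. If $\eps<r$ and $W[0,\tau]\subset B(x_0,r)$, then
\begin{equation}\label{earlier}
U_\eps(S)\geq U^\tau_\eps(S_r).
\end{equation}
Since $W_\tau$ has a density, the limit laws of the right sides of (\ref{later}) and (\ref{earlier}) are known. Letting $\eps\to0$, then $\tau\to0$, then $r\to0$, proves (\ref{gumbel}) for the starting point $x_0$.

Finally, (\ref{later}) with $\tau=1$ and (\ref{upper}) give $\PP(U_\eps(S)>b+z)\leq Ce^{-z/2}$ for $z\geq0$. For $1\leq z\leq b$, (\ref{earlier}) with $\tau=1/z$ and (\ref{lower}) give
$$\PP(U_\eps(S)\leq b-z)\leq Ce^{-cz}+Cz^{d/2}(e^{-z}+b^{-p})\leq Cz^{d/2-p}.$$
For $z>b$ this probability is zero. Since $p$ is arbitrary, every power of $U_\eps(S)-b$ is uniformly integrable as $\eps\to0$. This completes the proof of Proposition \ref{prob}. \qed

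\section{Proof of Proposition \ref{geom} and some examples}

We begin with two cases in which the constants are simple. A third example shows what remains true when formula (\ref{poly}) is of no use.

\subsection{First example: curves}

A segment of length $l$ is cut by a Poisson number of hyperplanes with mean $al$. It therefore meets $1+al$ cells on average, in agreement with $\rho_1=a$. For a smooth simple arc $S\subset\Sigma$, Theorem \ref{main} says that
$$U_\eps(S)-\log\frac1\eps-\log\log\frac1\eps-\log\big(a\lambda_1(S)\big)$$
converges to the standard Gumbel law.

\subsection{Second example: $d=3$}

Here $\kappa=2\pi$, $a=1/4$, $\rho_2=\pi/64$ and $\rho_3=\pi/384$.

\begin{corollary}
For $M=\R^3/\mathbb Z^3$, the variable
$$2\pi\eps\,T_\eps(M)-3\log\frac1\eps-3\log\log\frac1\eps-\log\frac{9\pi}{128}$$
converges to the standard Gumbel law. If $M$ is the closure of a bounded smooth domain of $\R^3$, the same is true of
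$$\frac{\pi\eps}{\lambda_3(M)}\,T_\eps(M)-2\log\frac1\eps-2\log\log\frac1\eps-\log\frac{\pi\lambda_2(\partial M)}{16}.$$
\end{corollary}

To leading order, a domain with a reflecting wall thus takes $4/3$ times as long to cover as a torus of the same volume. In dimension $d$ the factor is $2(d-1)/d$.

\subsection{Third example: arbitrary compact sets}

Lemma \ref{lpois} requires no regularity of the blocks, and this gives the following result.

\begin{corollary}
Let $S$ be any infinite compact subset of $\Sigma$. There are numbers
$$\beta_\eps=\log N\Big(S,\frac{\eps}{\log N(S,\eps)}\Big)+O(1)$$
such that, under $\PP_*$, the variable $U_\eps(S)-\beta_\eps$ converges to the standard Gumbel law.
\end{corollary}

For instance, if $N(S,r)$ is of order $r^{-D}$ with $D>0$, then $\beta_\eps=D\log\frac1\eps+D\log\log\frac1\eps+O(1)$.

\begin{proof}
Let $b$ be the displayed main term. For $q\geq1$ we have $N(S,r)\leq N(S,r/q)\leq Cq^dN(S,r)$. Hence $b\sim\log N(S,\eps)\to\infty$, $b=O(\log(1/\eps))$, and $ce^b\leq N(S,s)\leq Ce^b$.

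Fix $\ell\geq2$. We split an $s$-net $\cN$ of $S$ into groups by the region-growing procedure (see \cite{LR}). Pick a remaining point, and let $n_j$ be the number of remaining points within distance $j(\ell+2)s$ of it. Since $1\leq n_j\leq C(j\ell)^d$, some $j\geq1$, bounded in terms of $\ell$, satisfies $n_{j+1}\leq(1+1/\ell)n_j$. Remove these $n_j$ points as a group, discard the next $n_{j+1}-n_j$, and repeat.

The groups $G_i$ are more than $(\ell+2)s$ apart, and at most a fraction $1/\ell$ of $\cN$ is discarded. So the blocks $D_i=S\cap G_i^{+s}$ satisfy the hypotheses of Lemma \ref{lpois}. By (\ref{union}), the rest of $S$ meets $V$ with probability at most $C/\ell$.

Next we bound $h$ from below. Let $Y\subset\R^d$ be finite and $\frac12$-separated, and let $n(y)$ be the number of its points in the cell of $y$. Then $\E\,n(y)=\sum_{y'\in Y}e^{-a|y-y'|}\leq C$. By Jensen's inequality,
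$$H(Y)=\sum_{y\in Y}\E\frac1{n(y)}\geq c\card Y.$$
Applied to the rescaled groups, this gives $c\leq h\leq C$, with constants independent of $\ell$.

Put $\hat h_\eps=-\log\PP_*(U_\eps(S)\leq b)$. Apply Lemma \ref{lpois} at the levels $0$ and $z$, with the same blocks, and let $\ell\to\infty$. It follows that $\log\hat h_\eps$ stays bounded and that
$$\PP_*(U_\eps(S)\leq b+z)-\exp(-\hat h_\eps e^{-z})\to0.$$
By monotonicity in $z$, this convergence is locally uniform. Take $\beta_\eps=b+\log\hat h_\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{geom}}

\subsubsection{Preliminaries on Crofton's formula}

For a compact convex set $K\subset\R^d$ and $0\leq i<d$, Crofton's formula (see \cite{KR} or \cite[Theorem 5.1.1]{SW}) reads, in our normalization,
\begin{equation}\label{crof}
\int\mu_i(K\cap\Pi)\,\Theta(d\Pi)=\frac{(i+1)\,\omega_{i+1}}{2\,\omega_i}\,\mu_{i+1}(K).
\end{equation}
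Moreover, $\Theta$-almost every hyperplane either misses $K$ or \emph{cuts} it, in the sense that $K$ has points strictly on both sides.

\subsubsection{Detailed proof}

The set $K\cap\Pi_1\cap\dots\cap\Pi_j$ is convex, so its Euler characteristic $\mu_0$ is the indicator that it is non-empty. As in \cite{Ph}, we integrate out one object at a time. For $j\leq d$, applying (\ref{crof}) $j$ times gives
$$I_j(K)=\int\mu_0(K\cap\Pi_1\cap\dots\cap\Pi_j)\,d\Theta^{\otimes j}=\mu_j(K)\prod_{i=0}^{j-1}\frac{(i+1)\,\omega_{i+1}}{2\,\omega_i}=\frac{j!\,\omega_j}{2^j}\,\mu_j(K).$$
For $j>d$ we have $I_j(K)=0$, since $d+1$ generic hyperplanes have no common point.

For a finite family $\mathcal F$ of hyperplanes, let $f(K,\mathcal F)$ be the number of its cells that meet $K$. Let $g(K,\mathcal F)$ be the number of subfamilies, the empty one included, whose intersection meets $K$. The two numbers agree when $\mathcal F$ or $K$ is empty.

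Add a hyperplane $\Pi$ that misses or cuts $K$. A cell meeting $K$ yields two cells meeting $K$ if it meets $K\cap\Pi$, and one otherwise. Hence
$$f(K,\mathcal F\cup\{\Pi\})=f(K,\mathcal F)+f(K\cap\Pi,\mathcal F).$$
The number $g$ satisfies the same recursion, by separating the subfamilies that contain $\Pi$ from those that do not.

Almost surely, finitely many Poisson hyperplanes meet $K$, and each of them misses or cuts every intersection of $K$ with some of the others. By induction, $f=g$ almost surely. By the multivariate Mecke formula, the expected number of subfamilies of size $j$ counted by $g$ is $a^jI_j(K)/j!$. Summing over $j$ completes the proof. \qed

\section{Comparing with independent balls and with the discrete torus}

Let $n_\eps$ be the number of independent uniform balls of radius $\eps$ needed to cover $\R^d/\mathbb Z^d$. Janson's theorem \cite{Ja} says that
$$\omega_d\eps^dn_\eps-d\log\frac1\eps-d\log\log\frac1\eps-\log\frac{d^d\alpha}{\omega_d},\qquad\text{where }\ \alpha=\frac1{d!}\left(\frac{\sqrt\pi\,\Gamma(1+d/2)}{\Gamma((d+1)/2)}\right)^{d-1},$$
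converges to the standard Gumbel law. The expression in brackets equals $\pi\omega_{d-1}/\omega_d$, and Legendre's duplication formula gives $\omega_d\omega_{d-1}=2^d\pi^{d-1}/d!$. Therefore
$$\frac\alpha{\omega_d}=\omega_d\Big(\frac{\omega_{d-1}}{2\omega_d}\Big)^d=\Big(\frac d{d-2}\Big)^d\rho_d.$$
So the Brownian centring is smaller than Janson's by exactly $d\log\frac d{d-2}$. The reason is visible in (\ref{shift}). Brownian motion finds a ball of radius $r$ at a rate proportional to $r^{d-2}$, whereas independent points find it at a rate proportional to $r^d$. The hyperplanes bounding a hole are thus sparser by the factor $(d-2)/d$.

On the discrete torus of side $n$, the centring of the normalized cover time is $d\log n$ \cite{Be}, with no second logarithm. In the continuum the last holes have diameter of order $\eps/\log(1/\eps)$. The number of possible positions for them is of order $\eps^{-d}\log^d(1/\eps)$, and this accounts for the term $d\log\log(1/\eps)$.

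Theorem \ref{main} gives no rate of convergence, and it requires a smooth boundary. In a polyhedron, edges are harder to reach than faces but offer fewer positions for a hole. It would be interesting to find the limit law that results from this competition.

\end{document}
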